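\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\epsilon}

\title{Cones of divisors on the third symmetric product of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the nef cone and the pseudoeffective cone of the third symmetric product of a very general complex curve of large genus. The two cones share a boundary ray, whose slope is a cubic irrationality. The proof rests on an inequality of Nagata type for special configurations of lines in $\PP^3$, which we obtain by degenerating filtered vector bundles on the projective line.
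\end{abstract}

\maketitle

Fix a very general smooth complex projective curve $C$ of genus $g$, and write $C_n$ for its {\it $n$-th symmetric product}. For $n\geq 2$, the space $N^1_{\mathbb R}(C_n)$ has a basis formed by the class $x$ of $p+C_{n-1}$ and the pull-back $\theta$ of the principal polarization of the Jacobian, and one has $\theta^k x^{n-k}=g!/(g-k)!$ (\cite{ACGH}). Kouvidakis showed that the half-diagonal $\delta=(g+n-1)x-\theta$ spans one boundary ray of the pseudoeffective cone (\cite{Kou}). One boundary ray of the nef cone is spanned by $ngx-\theta$ (\cite{Pac}). To find the two remaining rays, one has to decide for which $a\geq 0$ the class $\theta-ax$ is pseudoeffective, and for which it is nef.

When $n$ is comparable to $g$, special linear series give the answer in several cases. The pseudoeffective cone is known for $n\geq g-2$ (\cite{Kou, Mus1, Mus2}). The nef cone is known when $n$ is at least the gonality, and for $g=2n$ (\cite{Pac}). For many other values of $n$, Tarasca's divisors of secant planes show that $\theta-(g/n)x$ is $\mathbb Q$-effective, and he asks when this class is extremal (\cite{Tar}).

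When $n$ is fixed and $g$ is large, the problem changes character. For $n=2$, both cones are bounded by $\theta-(g-\sqrt g)x$. Ciliberto and Kouvidakis reduced this statement to Nagata's conjecture on plane curves (\cite{CK}, see also \cite{Ross}), which has recently been proved by OpenAI (\cite{OAI1}). Our main result settles the case $n=3$.

\begin{thm}
\label{main}
There exists $g_0$ with the following property. Let $C$ be a very general curve of genus $g\geq g_0$, and let $\tau$ be the largest root of
\[
\tau^3-3g\tau+2g=0 .
\]
Then the pseudoeffective cone of $C_3$ is spanned by $\delta$ and $\theta-(g-\tau)x$, and the nef cone of $C_3$ is spanned by $3gx-\theta$ and $\theta-(g-\tau)x$.
\end{thm}

As far as we know, neither cone of $C_3$ had been determined in any genus $g\geq 7$. One has $\tau=\sqrt{3g}-1/3+O(g^{-1/2})$. An integer root of the cubic would satisfy $(3\tau-2)\mid 8$, which forces $g\leq 2$. Hence the common ray has a slope of degree three over $\mathbb Q$, and it contains the class of no divisor. It follows that every effective divisor on $C_3$ whose class is a positive multiple of $\theta-ax$, with $a\geq0$, is {\it ample}. This applies in particular to the ray $\theta-(g/3)x$ of the divisors of secant planes.

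The cubic in Theorem \ref{main} is the self-intersection of $\theta-(g-\tau)x$. In general $(\theta-ax)^n=n!\,L_n^{(g-n)}(a)$ is a Laguerre polynomial, and we expect its smallest zero to give both cones of $C_n$ whenever $g\gg n$. We do not prove this for $n\geq 4$, and we make no attempt to compute $g_0$.

As in \cite{CK, Ross}, we degenerate $C$ to a rational nodal curve. This leads to an interpolation problem along $g$ lines in $\PP^3$ (Theorem \ref{lines}). The same cubic appears in a conjecture on {\it general} lines in $\PP^3$ (see \cite{DHST}). That conjecture would not suffice here, since each of our lines is the intersection of two osculating planes of one twisted cubic.

We cut the interpolation problem into pieces, in the tradition of \cite{CM, Dum}. Since $\tau$ is irrational and no condition may be wasted, the cuts have to depend on real parameters. The framework is set up in \S\ref{systems}. In \S\ref{intervals} we treat one-dimensional pieces, using OpenAI's argument for Nagata's conjecture. Each cut of a triangle leaves a pentagon, and these are studied in \S\ref{pentagons}. In \S\ref{triangles} we handle triangles of integral size by means of B\'ezoutians, and reduce the triangle of size $\tau/2$ to these. Theorem \ref{main} is deduced in \S\ref{symprod}.

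\section{Balanced systems of weights}
\label{systems}

In this section, we introduce the vector bundles that we are going to degenerate. We write $c_+=\max(c,0)$, and we fix $\eta=10^{-4}$ throughout.

Let $P\subset\mathbb R^d$ be an interval ($d=1$) or a convex polygon ($d=2$). Let $V_N$ be the span of the Laurent monomials with exponent $Nu$, where $u\in P\cap\frac1N\mathbb Z^d$. A {\it weight} consists of a continuous function $\varphi$ on $P$ and, for each $N$, a basis of $V_N$ indexed by these $u$. A $V_N$-valued rational function on $\PP^1$ {\it satisfies} the weight at a point $q$ if its $u$-th coordinate has order at least $N\varphi(u)$ at $q$, for all $u$. This condition depends only on the filtration of $V_N$ by the spans of the sublevel sets of $\varphi$. A weight is {\it toric} if its basis is the monomial one, and {\it moving} if its basis depends on a free parameter.

A {\it system} is a finite list of weights. Its {\it mean} $T$ is the sum of the averages of their functions over $P$. Choose a general point of $\PP^1$ for each weight, and general values of the parameters. The functions that satisfy the weights and are regular elsewhere form a vector bundle, and we let $\cE_N$ be its twist by $\cO(\lceil TN\rceil)$. It has rank $O(N^d)$ and degree $o(N^{d+1})$. We say that the system is {\it balanced} if
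\[
h^0(\cE_N)=o(N^{d+1}).
\]
Equivalently, $\cE_N=\bigoplus\cO(a_i)$ with $\sum|a_i|=o(N^{d+1})$. Adding a constant to a weight has no effect. Rounding of orders and exponents changes $h^0$ by $O(N^d)$, and we will not mention it further.

We will use the following facts freely.

\begin{enumerate}
\item[(a)] By semicontinuity, a system is balanced if one of its specializations is. For instance, two weights with the same basis specialize to their sum when their points collide.

\item[(b)] On a rectangle, the tensor product of two balanced systems on the sides is balanced. This is clear from the splitting types.

\item[(c)] Consider a convex function on the monomials of a fixed degree $n$ in two linear forms $\ell,\ell'$. Its sublevel sets span spaces of the form $\ell^i\ell'^j\Sym^{n-i-j}$. When $\ell$ tends to $\ell'$, these tend to $\ell'^{i+j}\Sym^{n-i-j}$. Thus the weight tends to its monotone {\it rearrangement}.

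\item[(d)] Let $h_1,\dots,h_r$ be affine functions, and let $P_j\subset P$ be the cell where $h_j$ is the smallest. Multiplying the $u$-th coefficient by $\e^{Nh_j(u)}$ is, up to a scalar, a rescaling of the variables. Let the parameters depend on $\e$, and suppose that in the $j$-th rescaled variables the conditions force, as $\e\to0$, a system on $P_j$. Multiply the coefficients by $\e^{N\min_j h_j(u)}$ and take the limit of $H^0(\cE_N)$. The limit embeds in the direct sum of the spaces of solutions on the cells. Hence, if the system on every cell has mean $T$ and is balanced, then the original system is balanced.
\end{enumerate}

The next lemma cuts $\PP^1$ rather than $P$. We will also apply it in translates of the monomial basis.

\begin{lem}
\label{base}
Suppose that a system consists of two groups of weights $\cA$ and $\cB$, and of toric weights $\varphi_1,\dots,\varphi_r$. Let $\rho_j\in[0,1]$, and let $\gamma$ be an affine function. Assume that multiplication of the $u$-th monomial by $\e^{N\gamma(u)}$ preserves each weight in $\cA$, up to a change of its parameter. If the two systems
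\[
\cA\cup\Big\{\gamma+\sum\rho_j\varphi_j\Big\}\qquad\mbox{and}\qquad \cB\cup\Big\{-\gamma+\sum(1-\rho_j)\varphi_j\Big\}
\]
are balanced, then so is the original system.
\end{lem}

\begin{proof}
We bound $h^0$ by the sum of the two new values of $h^0$. By continuity we may assume $0<\rho_j<1$. We may also assume that the original weights are non-negative, so that sections are polynomials $s(z)=(s_u(z))_u$ of degree at most $TN$. Let $T'$ be the mean of the first new system. Place $\cA$ at points $\e z_k$, the weight $\varphi_j$ at $-\e^{\rho_j}$, and $\cB$ at fixed points. Write
\[
s_u(z)=r_u(z)\prod_j(z+\e^{\rho_j})^{N\varphi_j(u)},\qquad \tilde s_u(z)=\e^{N(\gamma(u)-T')}s_u(\e z).
\]
Choose the parameters of $\cA$ so that $\tilde s$ satisfies fixed general conditions at the $z_k$. Now take the limit, as $\e\to0$, of the space of pairs $(\tilde s,s)$. Put $n_u=N(T'-\gamma(u)-\sum\rho_j\varphi_j(u))$. The monomial $z^i$ of $r_u$ contributes $\e^{i-n_u}(z^i+o(1))$ to $\tilde s_u$, and $z^{i+N\sum\varphi_j(u)}+o(1)$ to $s_u$. In the limit, $\tilde s_u$ therefore has degree at most $n_u$, and $s_u$ vanishes at $0$ to order at least $n_u+N\sum\varphi_j(u)$. Thus $\tilde s$ and $z^{-NT'}s$ are sections for the two new systems.
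\end{proof}

By iterating Lemma \ref{base}, one can share a weight among several groups in arbitrary proportions.

Suppose now that $V_N=\Sym^{sN}U$, with $\dim U=2$ or $3$. A weight is {\it linear} if it is induced by assigning real numbers to a basis of $U$. Its {\it slope} is the difference between the largest and the smallest of these numbers. The induced filtration assigns $\dim U'$ of these numbers to a subspace $U'\subset U$. Let $\deg(U')$ be their sum, minus $\dim U'$ times the average of all the numbers. Then $|\deg(U')|$ is at most $2/3$ of the slope.

\begin{lem}
\label{stable}
Consider a system of linear weights whose slopes add up to at most $1$. Assume that for every subspace $U'\subset U$, the sum of the numbers $\deg(U')$ over all the weights is non-negative. Then the system is balanced.
\end{lem}

\begin{proof}
For fixed flags, the hypotheses are finitely many linear inequalities with rational coefficients. Hence we may assume that the weights are rational. They make $U\otimes\cO$ into a parabolic bundle. After normalizing the parabolic degree to be zero, a subbundle has parabolic degree equal to its degree minus the sum of the numbers $\deg$ of its fibers. This is non-positive for constant subbundles by assumption, and at most $-1+2/3$ for the others. So the parabolic bundle is semistable. On a suitable Galois cover it becomes an ordinary semistable bundle, whose symmetric powers are semistable (\cite[\S 6.4]{Laz}). Thus $\cE_N(-c)$ has no sections for some $c$ independent of $N$.
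\end{proof}

Our main example is
\[
U=\langle e_0,e_1,e_2\rangle,\qquad e_0=1,\quad e_1=y_1+y_2,\quad e_2=y_1y_2 .
\]
The group $\SL_2$ acts on $U$, preserving the conic formed by the elements $\ell_p=e_2-pe_1+p^2e_0$. We index $(e_2^{u_1}e_1^{u_2-u_1}e_0^{s-u_2})^N$ by the point $(u_1,u_2)$ of the triangle
\[
\Delta_s:=\{0\leq u_1\leq u_2\leq s\}.
\]
A {\it principal weight of size} $\sigma$ is an $\SL_2$-translate of the toric weight $\sigma(u_1+u_2)$.

\begin{lem}
\label{linear}
The following systems of linear weights are balanced.

i) For $\dim U=2$: at least four weights with general flags and slopes in $[\eta,3\eta]$, and one weight whose slope is at most the sum of their slopes.

ii) For $U=\langle e_0,e_1,e_2\rangle$: a collection of $8n$ general principal weights of size $\sigma=100\eta$, and one weight of slope at most $9n\sigma$.

iii) For $U=\langle 1,x_1,x_2\rangle$: two families of moving weights $-k\cdot{\rm ord}_{x_i=p}$, for $i=1,2$, with slopes $k\in[\eta,3\eta]$, and one weight of slope at most $B$. Here we assume that the total slopes of the two families differ by at most $B$ and are large in terms of $B$.
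\end{lem}

\begin{proof}
In each case we divide the moving weights into groups, share the last weight among the groups, and apply Lemma \ref{stable}.

In $(i)$, use groups of four to seven weights, with shares proportional to their total slopes. In each group the flags are distinct, and no slope exceeds the sum of the others.

In $(ii)$, use groups of eight weights and equal shares. A point of $\PP(U)$ lies on two tangents of the conic, and a line meets the conic in two points, counted with multiplicity. So on any proper non-zero subspace the principal weights contribute at least $6\sigma=\frac23\cdot9\sigma$.

In $(iii)$, form groups in which the two families have total slopes $k_1,k_2\in[95\eta,110\eta]$, and use shares of slope at most $\eta$. A one-dimensional subspace contains at most one of the forms $x_i-p$. A two-dimensional subspace contains either at most one form from each family, or one whole family and no form from the other. The moving weights thus contribute at least the smaller of $\frac13(k_1+k_2)-3\eta$ and $\frac23(k_1+k_2)-\max k_i$. Both numbers exceed $\eta$.
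\end{proof}

\section{Systems on intervals}
\label{intervals}

In this section, we study weights given by the order of vanishing in one variable. The first lemma is Nagata's inequality for a weighted degree. Its proof is the argument of OpenAI (\cite{OAI1, OAI2}, see also the accounts in \cite{Tev, Ito}). We include it because we need arbitrary real weights.

\begin{lem}
\label{nagata}
Let $a,b\geq3$ be real numbers such that $K=ab$ is an integer, and set $\deg(z^iy^j)=i/a+j/b$. A non-zero polynomial with multiplicity at least $N$ at $K$ general points of $\mathbb C^2$ has degree at least $N$.
\end{lem}

\begin{proof}
Otherwise there is $D<N$ such that a solution of degree at most $D$ exists for any $K$ points. Let $G=zy+z^3+y^3$, and put $c=\deg G=3/\min(a,b)\leq1$. Choose analytic coordinates at the node such that $G=\xi\xi'$. Since $Kc^2\geq9$, we can choose $\vartheta\in(0,1)$ such that $n:=Kc(1-c(1-\vartheta))$ is an integer.

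Fix a monomial order refining the degree. A polynomial of degree at most $D$ can be written as $\sum f_k\cdot(G-\e)^k$, where $\deg f_k\leq D-kc$ and no monomial of $f_k$ is divisible by the leading monomial of $G$. Given $K$ points $(X_i,H_i)\in(\mathbb C^*)^2$, impose the multiplicities at the points $\xi=\e^\vartheta X_i$, $G=\e+\e'H_i$. Letting $\e'\to0$, we obtain a non-zero function $\sum f_k|_{G=\e}\,H^k$ with multiplicity at least $N$ at the points $(\xi,H)=(\e^\vartheta X_i,H_i)$.

Now let $\e\to0$. Along a subsequence, each non-zero $f_k$ converges after scaling to a polynomial not divisible by $G$. By B\'ezout's theorem, the orders $\alpha,\alpha'$ of the limit on the two branches satisfy $\alpha+\alpha'\leq d_k:=Kc(D-kc)$. Write the scaled $f_k|_{G=\e}$ as $\sum_{i\geq0}a_i\xi^i+\sum_{i>0}a_{-i}\xi'^i$, and substitute $\xi=\e^\vartheta X$ and $\xi'=\e^{1-\vartheta}/X$. The largest term has size at least a constant times $\e^{\vartheta(1-\vartheta)d_k}$. Hence only the powers $X^i$ with $-\vartheta d_k\leq i\leq(1-\vartheta)d_k$ can survive. After normalizing the whole sum, we obtain a non-zero Laurent polynomial $F(X,H)$ with multiplicity at least $N$ at the $(X_i,H_i)$. Its Newton polygon lies in a translate of $D\cdot Q$, where $Q$ has vertices $(0,0)$, $(Kc,0)$, and $(\vartheta Kc,1/c)$.

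The point $(n,1)$ lies on the side of $Q$ opposite to the origin, and $Q$ has width $K$ for the linear form $i-nj$. Take all the points on the curve $X^nH=1$, and write $F=(1-X^nH)^kF'$ with $k$ maximal. The Newton polygon of $F'$ lies in a translate of $(D-k)Q$. So $F'$ has at most $(D-k)K$ zeros on the curve. It has at least $(N-k)K$ of them, a contradiction.
\end{proof}

Let $y$ be one of the variables and $v$ the corresponding coordinate on $P$. The slices of $P$ in the direction $v$ are intervals $[v_0,v_0+c]$. A {\it point weight} of {\it width} $\mu$ and {\it slope} $\kappa$ in the direction $v$ is the moving weight given on each slice by the basis $y^{Nv_0}(y-p)^{N(v-v_0)}$ and the function
\begin{equation}
\label{pointweight}
\kappa\,(\mu+v_0-v)_+ .
\end{equation}
We call it a {\it unit weight} if $\mu=\kappa=1$. A unit weight at $q$ imposes multiplicity $N$ along $\{z=q,\ y=p\}$. If $P$ is an interval of length at most $\mu$, a point weight is linear.

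\begin{lem}
\label{merge}
Let $\mu\geq3/\eta$, and assume that all slices have length at least $\mu$. Any $A\geq5\eta\mu^2$ unit weights in one direction can be specialized to at least four point weights of width $\mu$, with slopes in $[\eta,3\eta]$ and total slope $A/\mu^2$. The mean does not change.
\end{lem}

\begin{proof}
Divide the unit weights into at least four groups of sizes $K\in[\eta\mu^2,3\eta\mu^2]$. For one group put $a=K/\mu\geq3$ and $b=\mu$. In coordinates centered at a general point $(q,p)$, place its members at $(\e^{1/a}q_k,\e^{1/b}p_k)$. Suppose that polynomials $F_\e$ of bounded degree have multiplicity at least $N$ at these points and converge to $F_0\neq0$. A normalized limit of $F_\e(\e^{1/a}z,\e^{1/b}y)$ has weighted degree at most the weighted order of $F_0$. By Lemma \ref{nagata}, this order is at least $N$. Applied to each slice, this is the condition imposed by a point weight of width $\mu$ and slope $K/\mu^2$. Its integral over each slice is $K/2$, as required.
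\end{proof}

We refer to this operation as {\it merging}.

\begin{lem}
\label{interval}
On an interval of length $c\geq3/\eta$, consider a system of mean $T$ formed by unit weights and by toric weights $\varphi_1,\dots,\varphi_r$, with $r\geq1$. Assume that each $\varphi_j$ is convex and piecewise affine with at most one break. If $T\geq\sum_j(\max\varphi_j+10\eta c)$, then the system is balanced.
\end{lem}

\begin{proof}
For $\varphi=\varphi_j$, let $\gamma$ be the affine function that agrees with $\varphi$ at both ends. Let $\lambda$ be the absolute value of its derivative, and put $h=\max(\gamma-\varphi)$. Then $\max\varphi$ exceeds the average of $\varphi$ by $(\lambda c+h)/2$. A unit weight has average $1/(2c)$. So we can assign to $\varphi$ two groups of unit weights, of sizes at least $(\lambda+5\eta)c^2$ and $(h/c+5\eta)c^2$.

By Lemma \ref{base}, it suffices to treat $\gamma$ with the first group and $\varphi-\gamma$ with the second. The family of unit weights is invariant under $\SL_2$, so by (c) we may replace $\varphi-\gamma$ by its rearrangement. This is a linear weight of slope $h/c$. Merge both groups to width $c$ and apply Lemma \ref{linear} $(i)$.
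\end{proof}

Finally, we describe how to {\it cut along a wall} $v=b$ that meets all slices. Apply (d) with the functions $v$ and $b$. Toric weights and weights in the other direction restrict to the two cells. A point weight in the direction $v$ can be {\it kept on the right}, by leaving $p$ fixed. It then acts only on the cell $v\geq b$, and we do this only if its width is at most the length of that cell. It can also be {\it sent to the left}, by taking $p=\e p'$. It then gives a point weight on the cell $v\leq b$. Since $(y-\e p')^j$ tends to $y^j$, it also gives on the cell $v\geq b$ the {\it toric} weight (\ref{pointweight}), which we call its {\it overflow}. In both cases, the integral of the weight over each slice is preserved.

\section{Systems on pentagons}
\label{pentagons}

In this section, we treat a rectangle with one corner removed. We cut it into a triangle and three rectangles, and use overflows to make the four means equal.

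\begin{prop}
\label{pentagon}
Fix $B>0$. Suppose that $10^7\leq t_1\leq t_2\leq B$ and $1/4\leq w\leq\min(t_1/4,t_2/100)$. Put $c_i=t_i+w$ and
\[
P=\{0\leq v_1\leq c_1,\ 0\leq v_2\leq c_2,\ v_1+v_2\geq w\}.
\]
Consider a system of mean $T$ on $P$, formed by $K_i$ unit weights in the direction $v_i$, for $i=1,2$, and by the toric weight
\[
\chi=\sum_{i=1}^2\big(\sigma_iv_i+\rho_i(v_i-c_i+1)_+\big),
\]
where $0\leq\rho_i\leq1$, $|\sigma_i|\leq B$, and $\sigma_1+\sigma_2\geq1/3$. Assume that $|K_1/(t_1T)-1|\leq10^{-3}$. If $T$ is large in terms of $B$, then the system is balanced.
\end{prop}

\begin{proof}
All implied constants depend only on $B$.

\vskip4pt
\noindent{\it Step 1: the cut.}
We cut along $v_1=w$ and $v_2=w$. In each direction $v_i$, we merge some unit weights to widths in $[w,t_i]$ and send them to the left. The other unit weights are kept on the right. Let $\kappa_i$ be the total slope of the merged weights, and let $m_i$ be the average of their widths, weighted by the slopes. We take
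\[
\kappa_1=\kappa+\frac{\sigma_2-\sigma_1}4,\qquad\kappa_2=\kappa+\frac{\sigma_1-\sigma_2}4
\]
for some $\kappa$, so that
\begin{equation}
\label{slack}
\kappa_2\geq\kappa_1-\sigma_2+\tfrac16,\qquad\kappa_1\geq\kappa_2-\sigma_1+\tfrac16 .
\end{equation}
Set
\[
\xi_i=\kappa_i\Big(m_i-\frac{2w}3\Big),\qquad X_i=\xi_i+\frac{\kappa_iw}6,\qquad Y_i=\frac{K_i/2-wX_i}{t_i}.
\]
Integrating (\ref{pointweight}), we find that the weights in the direction $v_1$ contribute to the means of the four cells as follows:
\[
\begin{array}{c|c|c|c}
v_1,v_2\leq w & v_1\leq w\leq v_2 & v_2\leq w\leq v_1 & v_1,v_2\geq w\\ \hline
\xi_1+\kappa_1w/3 & X_1 & Y_1+\xi_1w/(2t_1) & Y_1
\end{array}
\]
The direction $v_2$ is symmetric. Since the total integral is preserved, the four means equal $T$ if and only if $\xi_1,\xi_2,\kappa$ satisfy three linear equations. Up to constant terms of size $O(1)$, these are
\[
\xi_1+\xi_2+\frac23\kappa w=T,\qquad\frac{\xi_1}{t_1}+\frac{\xi_2}{t_2}=\frac23\kappa,\qquad Y_1=X_1+\frac{\xi_2w}{2t_2}.
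\]
The first two are solved by $\xi_i=\alpha_it_iT/c_i$ and $\kappa=\frac32T(\alpha_1/c_1+\alpha_2/c_2)$, with $\alpha_1+\alpha_2=1$. The third then reads
\[
\alpha_1\Big(1+\frac w{4t_1}\Big)+\alpha_2\,\frac w{c_2}\Big(\frac12+\frac{c_1}{4t_1}\Big)=\frac{K_1}{2t_1T}.
\]
The two coefficients lie in $[1,17/16]$ and $[0,1/100]$. So there is a unique solution, and $0.46\leq\alpha_1\leq0.51$. The solution $(\xi_1,\xi_2,\kappa)$ of the exact equations differs from this one by $O(1)$. In particular $\kappa\asymp T$ and $Y_i\geq X_i$, and up to $o(1)$ we have $\frac23\alpha_it_1\leq\xi_i/\kappa\leq\frac23t_i$.

We realize $\kappa_i$ and $m_i$ with two widths $m,m'$. We need integers $A,A'$ such that
\[
A/m^2+A'/m'^2=\kappa_i,\qquad A/m+A'/m'=\kappa_im_i .
\]
Start from the real solution with widths $m_i\pm\frac12$ and $A/m^2=A'/m'^2$. Round $A$ and $A'$, and correct $m,m'$ by $O(1/T)$. The inverse function theorem allows this because $m\neq m'$. Each width $m$ used in the direction $v_i$ satisfies
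\begin{equation}
\label{widths}
0.3\,t_1+\tfrac23w\leq m\leq0.9\,t_i .
\end{equation}

\vskip4pt
\noindent{\it Step 2: the cells $v_1,v_2\leq w$ and $v_1,v_2\geq w$.}
The first cell is a triangle. In the variables $x_i=1/y_i$ it carries a system as in Lemma \ref{linear} $(iii)$.

The second cell carries a tensor product. Sum the overflows of equal width. In the factor $v_i$, the maxima of the toric weights add up to $X_i-\kappa_iw/2+O(1)$, while the mean is $Y_i+O(1)$. Hence the number of unit weights kept on the right is indeed positive, and Lemma \ref{interval} applies.

\vskip4pt
\noindent{\it Step 3: the two remaining cells.}
We treat $v_2\leq w\leq v_1$, the other cell being identical. Put $v=v_1-w\in[0,t_1]$. Apart from $\chi$, the weights in the direction $v_2$ are linear, of total slope $\kappa_2$. The unit weights and overflows in the direction $v$ contribute to the mean
\[
T-X_2+O(1)=\kappa_1(m_1-w/6)+O(1).
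\]
By Lemma \ref{base} and (\ref{slack}), we can separate the two widths. We obtain two systems, each consisting of
\begin{itemize}
\item a toric weight $k(m-v-v_2)_++\chi$, with $k\asymp T$;
\item linear moving weights in the direction $v_2$, of total slope at least $k-\sigma_2$;
\item unit weights in the direction $v$, which together with the toric weight contribute $Z=k(m-w/6)+O(1)$ to the mean.
\end{itemize}
In one of the two systems, $\chi$ and $\sigma_2$ are replaced by $0$.

We cut such a system along $v=m-w$, and then along $v=m$. Call the cells $Q_1,Q_2,Q_3$, from left to right. To $Q_1$ we send as many unit weights as are needed to give it the correct mean. We must arrange that this number is an integer. Before cutting, use Lemmas \ref{base} and \ref{interval} to split off a bounded number of unit weights together with $\gamma=\sigma v$, for some $\sigma\in[0,1]$. This replaces $\chi$ by $\chi-\sigma v$. The required number then varies continuously with $\sigma$, and by more than $1$, so it can be made an integer.

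To $Q_2$ we send $A$ unit weights merged to a width $\mu$, where $\mu-w\in[3/\eta,3/\eta+1]$. Let $k'=A/\mu^2$. The toric weight has average $kw/6+O(1)$ on $Q_2$. So the mean is correct when
\[
k'(\mu-w/2)=k(m-w/3)+O(1),
\]
where the right-hand side does not depend on $\mu$. As $\mu^2/(\mu-w/2)$ is strictly increasing, we can choose $\mu$ so that $A$ is an integer. By (\ref{widths}) we have $k'\geq2k$. The mean on $Q_3$ is now correct as well.

The cells $Q_1$ and $Q_3$ carry tensor products. Their factors in the direction $v_2$ are balanced by Lemma \ref{linear} $(i)$, because the toric weight has slope $k-\sigma_2$ on $Q_1$ and $|\sigma_2|$ on $Q_3$. Their factors in the direction $v$ have mean $Z+O(1)$. The maxima of the toric weights in these factors add up to $k(m-w/2)+O(1)$ on $Q_1$, and to $k'(\mu-w)+O(1)$ on $Q_3$. Both are at most $Z-kw/6+O(1)$. So both cells receive a positive number of unit weights, and Lemma \ref{interval} applies.

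\vskip4pt
\noindent{\it Step 4: the square $Q_2$.}
Put $v'=m-v\in[0,w]$. On $Q_2$ the toric weight is
\[
(kv'+\chi)-k\min(v',v_2),
\]
and the first summand is affine. The moving weights are linear, with total slopes at least $2k$ and $k-O(1)$ in the two directions. Use Lemma \ref{base} to split off $\gamma=kv'+\chi$, together with moving weights of total slopes $k+O(1)$ and $O(1)$. The part split off is balanced by (b) and Lemma \ref{linear} $(i)$. A total slope of at least $k-O(1)$ remains in each direction.

Let $y_1,y_2$ now be the variables with exponents $Nv'$ and $Nv_2$, and let $\SL_2$ act diagonally on them. Put $\sigma=100\eta$ and $n=\lceil k/(9\sigma)\rceil$. Divide the remaining moving weights into $8n$ groups, each of total slope at least $\sigma$ in both directions. Split off each group together with a general $\SL_2$-translate of $\gamma=\sigma(v'+v_2)$. These parts are again balanced by (b) and Lemma \ref{linear} $(i)$.

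We are left with the $8n$ weights $-\gamma$ and with $-k\min(v',v_2)$, which measures divisibility by $y_1y_2$. All of them respect the decomposition into symmetric and skew-symmetric polynomials
\[
V_N=\Sym^{wN}U\oplus(y_1-y_2)\Sym^{wN-1}U .
\]
On both summands we obtain a system as in Lemma \ref{linear} $(ii)$.
\end{proof}

\section{Systems on triangles}
\label{triangles}

In this section, we work on $\Delta_s$, so that $V_N=\Sym^{sN}U$. A {\it line weight} is a moving $\SL_2$-translate of the toric weight $(1-u_1)_+$. It imposes multiplicity $N$ along $\{z=q,\ \ell_p=0\}$. For $s\geq1$ its integral is $s/2-1/6$, and its average is $1/\nu(s)$, where
\[
\nu(s):=\frac{3s^2}{3s-1}=s+\frac13+\frac1{9s-3}.
\]
We denote by $\cT(s,K)$ the system on $\Delta_s$ formed by $K$ line weights and the toric weight $u_2$.

To {\it cut a triangle}, write $s=t_1+w+t_2$ with $t_i\geq1$ and $w>0$. Apply (d) with the functions $u_1+u_2$, $u_1+t_1$, and $2t_1+w$. The cells are the triangles $\{u_2\leq t_1\}$ and $\{u_1\geq t_1+w\}$, of sizes $t_1$ and $t_2$, and a pentagon. In the coordinates $v_1=t_1+w-u_1$ and $v_2=u_2-t_1$, the pentagon has the form considered in Proposition \ref{pentagon}.

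Take $p=\e p'$ for $K_1$ of the line weights, and leave $p$ fixed for the other $K_2$. The $i$-th group gives line weights on the $i$-th triangle. On the pentagon, the forms $\ell_p$ of the two groups become $e_2-p'e_1$ and $e_1-pe_0$. So they give unit weights in the directions $v_1$ and $v_2$. All integrals are preserved. Suppose that the other weights add up to an affine function $\chi$. Then all three cells have mean $T$ as soon as
\begin{equation}
\label{cutcond}
K_i=\nu(t_i)\,\big(T-\chi(b_i)\big)\qquad\mbox{for }i=1,2,
\end{equation}
where $b_i$ is the barycenter of the $i$-th triangle. We may also allow toric summands $\rho_1(1-u_1)_+$ and $\rho_2(1-s+u_2)_+$, by counting $\rho_i$ as a fractional part of $K_i$.

We first treat triangles of integral size. Let $m\geq10^7$ be an integer, and let $\beta$ be the linear weight that assigns the numbers $0$, $1$, $2-1/m$ to $e_2,e_1,e_0$. A {\it packet} is a moving $\SL_2$-translate of $\beta$.

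\begin{lem}
\label{bezout}
To prove that a system on $\Delta_m$ is balanced, one may replace $m^2$ line weights by one packet.
\end{lem}

\begin{proof}
Let $f(z,y)$ and $h(z,y)$ be general polynomials of degree $m$, with top-degree forms $f_0,h_0$. Place the line weights at their $m^2$ common zeros $(q_k,p_k)$. Regard $V_N$ as the space of symmetric polynomials of degree at most $mN$ in each of $y_1,y_2$. The weights define the submodule of $V_N[z]$ of polynomials with multiplicity at least $N$ along the lines $\{z=q_k,\ y_1=p_k\}$. The B\'ezoutian
\[
R=\frac{f(z,y_1)h(z,y_2)-f(z,y_2)h(z,y_1)}{y_1-y_2}
\]
vanishes on these lines.

Write $N=a+b+1$ with $a,b\geq0$. Every binary form of degree $m(a+1)$ lies in $(f_0,h_0)^a$. It is therefore the top-degree form of an element of $(f,h)^a$. For two such elements $F,F'$, the submodule contains
\[
\prod_k(z-q_k)\cdot R^b\cdot\big(F(z,y_1)F'(z,y_2)+F(z,y_2)F'(z,y_1)\big).
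\]
Contract the points $(q_k,p_k)$ to the origin by a homothety. The limit submodule contains the top-degree forms of these polynomials. So it contains the products of $z^{m^2}R_0^b$ with all monomials of degree $m(a+1)$ in $e_2,ze_1,z^2e_0$, where $R_0$ is the B\'ezoutian of $f_0,h_0$.

Next let $(f_0,h_0)$ tend to $(z^{m-1}y,z^m)$, so that $R_0$ tends to $z^{2m-1}$. Taking $b=\min(\lfloor l/m\rfloor,N-1)$, we see that the new limit contains
\[
z^{\,j+(2-1/m)l+O(1)}\,e_2^ie_1^je_0^l\qquad\mbox{whenever }i+j+l=mN .
\]
Up to a bounded shift, it thus contains the submodule defined by $\beta$. The average of $\beta$ is $m-1/3=m^2/\nu(m)$, so the two colengths differ by $O(N^2)$. The same is then true of the two values of $h^0$. The whole construction can be translated by $\SL_2$.
\end{proof}

\begin{prop}
\label{integral}
Fix $B>0$. Consider the system on $\Delta_m$ formed by $K$ line weights and by a toric weight $\rho(1-u_1)_++\lambda_1u_1+\lambda_2u_2$, where $0\leq\rho\leq B$ and $|\lambda_i|\leq B$. If $K$ is large in terms of $m$ and $B$, then the system is balanced.
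\end{prop}

\begin{proof}
Specialize fewer than $m^2$ line weights to $(1-u_1)_+$ and add them to the toric weight, so that the number of the others is divisible by $m^2$. Replace these by packets. Below, bounded means bounded in terms of $m$ and $B$.

\vskip4pt
\noindent{\it Step 1: sufficiently many packets and one bounded affine toric weight form a balanced system.}
After adding one packet to the affine weight if necessary, we may assume that the number of packets is even. By Lemma \ref{base}, we reduce to an even number $J\in[12,22]$ of packets and one linear weight of slope at most $1/m$.

Write $U=\Sym^2W$, with $\dim W=2$. The principal weight $(0,1,2)$ is induced by an elementary modification of $W\otimes\cO$. Let $\mathcal W\subset W\otimes\cO$ be the result of these $J$ modifications. They are general, so $\mathcal W\cong\cO(-J/2)^2$. The construction can be reversed. Hence, in this trivialization, the kernels of $\mathcal W\to W\otimes\cO$ at the $J$ points are general lines.

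Relative to $\Sym^2\mathcal W$, each packet becomes the weight $(0,0,-1/m)$, where $-1/m$ is assigned to the square of the kernel. Conditions of slope at most $1$ are unchanged when the local frame is multiplied by $1+O(z-q)$. So we again have a system of linear weights. A proper subspace contains at most two of the $J$ squares, since they lie on a conic. The packets thus contribute at least $(J/3-2)/m\geq2/m$ to its degree, and Lemma \ref{stable} applies.

\vskip4pt
\noindent{\it Step 2: at the cost of boundedly many packets, one can add any bounded affine function to a toric weight.}
Up to a constant, $\beta=-(u_1+u_2)+u_2/m$. The sum of $\beta$ and of its image under $e_0\leftrightarrow e_2$ is, up to a constant, the linear weight equal to $0$ on $\langle\ell_0,\ell_\infty\rangle$ and to $1/m$ on a complement. Moving $\infty$ to $0$ on the conic, we specialize it to $\beta'=-u_2/m$.

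Up to a constant, every affine function is a multiple of $u_1+u_2$ plus a non-negative multiple of $\beta$ or of $\beta'$. Apply Lemma \ref{base}, taking for $\cA$ a large set of packets and for $\gamma$ a multiple of $u_1+u_2$. Share a sum of copies of $\beta$ or $\beta'$ in the appropriate proportion, and keep the given toric weight entirely with $\cB$. The system containing $\cA$ is balanced by Step 1.

\vskip4pt
\noindent{\it Step 3.}
By Step 2, we may assume that the toric weight is
\[
\varphi=\rho(1-u_1)_++\frac\rho m\,u_1+\lambda u_2,\qquad\mbox{where }\lambda=\frac{\rho(m-1)}{m^2}.
\]
We claim that $\varphi$ degenerates to a linear weight $\Lambda$ under ${\rm GL}(U)$. Rearranging on the slices $u_2={\rm const}$, as in (c), we obtain
\[
\frac\rho m+\lambda\max\{u_1,\ m(1-u_2+u_1)\}+\lambda u_2 .
\]
A slice $u_1={\rm const}$ has length $m-u_1$. On it, this function has one break. It takes the value $\rho/m+\lambda(m+u_1)$ at both ends, and its minimum is smaller by $\lambda(m-u_1)(1-1/m)$. Rearranging on these slices therefore gives an affine function, as claimed. It follows that $\varphi$ and a general ${\rm GL}(U)$-translate of $-\Lambda$ form a balanced system.

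The filtration defined by $\varphi$ is invariant under the three-dimensional subgroup of ${\rm PGL}(U)$ that preserves $\langle e_2\rangle$, $\langle e_0\rangle$, and $\langle e_0,e_1\rangle$. Suppose that an element of this group fixes the osculating flag of the conic at $\ell_1$. Then it fixes the lines spanned by $e_0$, $e_0-e_1$, $2e_0-e_1$, $e_2$, and $\ell_1$, so it is trivial. The osculating flag thus lies in the open orbit, and we may use it as the flag of $-\Lambda$. We create this weight by applying Step 2 to the zero weight, in an $\SL_2$-translate of the monomial basis, with all the remaining packets in $\cA$.
\end{proof}

Define $s_0>3m$ by $\nu(s_0)=\nu(m)+\nu(2m)$, and put
\[
a(s)=\nu(m)(s-m),\qquad b(s)=\nu(2m)(s-2m).
\]
As $m\to\infty$, one finds
\[
s_0=3m+\frac13+\frac7{54m}+O(m^{-2}),\qquad a(s_0)\sim2m^2,\qquad b(s_0)-a(s_0)\to-\frac1{27}.
\]
From now on we fix $m\geq10^7$ such that $0<a(s_0)-b(s_0)<1$.

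\begin{lem}
\label{block}
Fix $B>0$. If $K$ is large in terms of $B$ and $|s-s_0|\leq B/K$, then $\cT(s,K)$ is balanced.
\end{lem}

\begin{proof}
Specialize two line weights to $(1-u_1)_+$ and $(1-s+u_2)_+$. Apply Lemma \ref{base} with $\gamma=-\sigma(u_1+u_2)$, sharing these two weights and $u_2$. We obtain two systems, labeled $+$ and $-$, with affine parts $\lambda^\pm u_2\mp\sigma(u_1+u_2)$, where $\lambda^++\lambda^-=1$. Write their numbers of line weights, fractional parts included, as $\nu(s)T^\pm$. Thus $T^++T^-=K/\nu(s)$.

We cut the first system with $(t_1,t_2)=(m,2m)$, and the second with $(t_1,t_2)=(2m,m)$. Writing $a=a(s)$ and $b=b(s)$, condition (\ref{cutcond}) becomes
\begin{align*}
K_1^+&=\nu(m)T^+-a\big(\sigma-\tfrac23\lambda^+\big), & K_2^+&=\nu(2m)T^++b\big(\sigma-\tfrac13\lambda^+\big),\\
K_1^-&=\nu(2m)T^-+b\big(\sigma+\tfrac23\lambda^-\big), & K_2^-&=\nu(m)T^--a\big(\sigma+\tfrac13\lambda^-\big).
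\end{align*}
We need $K_1^\pm+K_2^\pm=\nu(s)T^\pm$, that is,
\begin{align*}
(\nu(s)-\nu(s_0))\,T^+&=(b-a)\sigma+\tfrac13(2a-b)\lambda^+,\\
(\nu(s)-\nu(s_0))\,T^-&=(b-a)\sigma+\tfrac13(2b-a)\lambda^- .
\end{align*}
Suppose that $|T^+-T^-|\leq2$. The left-hand sides are then bounded and differ by $O(1/K)$. So there is a unique solution, with $\lambda^\pm\in[1/3,2/3]$ and $\sigma$ bounded. As $T^+$ varies in this range, $\sigma$ and $\lambda^\pm$ vary by $O(1/K)$, and $K_1^++K_1^-$ varies by about $2m$. Choose $T^+$ so that $K_1^++K_1^-$ is an integer. Then $K_2^++K_2^-$ is an integer too, and the two shared line weights supply the four fractional parts.

The four triangles are balanced by Proposition \ref{integral} and the symmetry $e_0\leftrightarrow e_2$. The two pentagons have $w$ close to $1/3$ and $\sigma_1+\sigma_2=\lambda^\pm$. They are balanced by Proposition \ref{pentagon}, after exchanging the two directions in the second one.
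\end{proof}

\begin{prop}
\label{triangle}
Let $g$ be a large integer, and let $t>1$ satisfy $g=\frac43t\,\nu(t)$. Then $\cT(t,g)$ is balanced.
\end{prop}

\begin{proof}
Implied constants depend only on $m$. Put $K(R)=(t+R/3)\nu(R)$, so that $K(t)=g$. The system $\cT(R,K(R))$ has mean $t+R$. By (\ref{cutcond}), it can be cut into $\cT(s,K_1)$, a pentagon, and $\cT(r,K(r))$, provided that the numbers of weights are integers and
\begin{equation}
\label{peel}
K(R)-K(r)=K_1=\nu(s)\big(t+R-\tfrac23s\big).
\end{equation}
Let $s=s_0+o(1)$ and $s_0/2\leq r<R\leq t$ satisfy (\ref{peel}), and put $w=R-r-s$. The function $K$ is convex, with
\[
K'(R)=(t+R/3)\big(1-(3R-1)^{-2}\big)+\nu(R)/3 .
\]
Since $K_1/(s+w)$ is a value of $K'$ on $[r,R]$, for large $t$ we obtain
\begin{equation}
\label{wbounds}
\frac14\leq w\leq\frac s4,\qquad\frac{K_1}{s+w}\leq\frac53t+1,\qquad\mbox{and}\qquad w\leq1\ \mbox{ if }r\leq200s .
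\end{equation}

We now choose a sequence of such cuts. At first we ignore integrality. Fix $s$, and iterate the map $R\mapsto r$ defined by (\ref{peel}), starting from $R_0=t$. Let $n$ be the largest index such that $R_n\geq s_0$ when $s=s_0$. Then $n\asymp t$ and $R_n\leq3s_0$. We have $\partial r/\partial R\geq1-O(1/t)$ and $\partial r/\partial s\leq-1/2$. Therefore $\partial R_n/\partial s\leq-ct$ for some constant $c>0$. So $R_n=s_0$ for some $s=s_0+O(1/t)$.

Next, move each $R_j$ with $j\geq1$ by $O(1/t)$, so that $K(R_j)$ becomes an integer. At each step, solve (\ref{peel}) for $s$ again. All the triangles cut off, and the last triangle, now have size $s_0+O(1/t)$ and carry $\asymp t$ line weights. They are balanced by Lemma \ref{block}.

It remains to treat the pentagons. They have $t_1=s$, $t_2=r$, $\sigma_1=0$, and $\sigma_2=1$. If $r\leq200s$, then Proposition \ref{pentagon} applies, after exchanging the two directions if $r<s$.

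If $r>200s$, cut along a wall $v_2=w+r'$, with $r'\in[100s,101s]$. The cell on the right is a rectangle. For its mean to be $t+R$, the number of unit weights in the direction $v_2$ kept on it must be
\[
(r-r')\Big(2t-\frac{K_1}{s+w}+r-r'\Big).
\]
Choose $r'$ so that this is an integer. The rectangle carries a tensor product. By (\ref{wbounds}), its factor in the direction $v_2$ has mean at least $R+t/6-1$, while the toric weight $u_2$ has maximum $R$. So Lemma \ref{interval} applies to this factor. It also applies to the other factor, with the zero toric weight. The cell on the left is a pentagon with $t_2=r'$, and it is balanced by Proposition \ref{pentagon}.
\end{proof}

\section{Divisors on the third symmetric product of a very general curve}
\label{symprod}

In this section, we turn Proposition \ref{triangle} into an inequality of Nagata type, and deduce Theorem \ref{main} from it.

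\begin{thm}
\label{lines}
Let $g$ be large, and let $\tau$ be as in Theorem \ref{main}. Let $p_1,q_1,\dots,p_g,q_g$ be very general complex numbers. Suppose that a non-zero symmetric polynomial in $y_1,y_2,y_3$ has degree at most $d$ in each variable, and multiplicity at least $N$ along each line $\{y_1=p_k,\ y_2=q_k\}$. Then $d\geq\tau N$.
\end{thm}

\begin{rem}
Such a polynomial is a form of degree $d$ in the elementary symmetric functions $e_0,e_1,e_2,e_3$. Put $L_p=e_3-pe_2+p^2e_1-p^3e_0$. The planes $L_p=0$ osculate a twisted cubic in $\PP^3$, and the form has multiplicity at least $N$ along the lines $L_{p_k}=L_{q_k}=0$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{lines}]
It suffices to show that the solutions of degree $\lfloor\tau N\rfloor$ and multiplicity $N$ form a space of dimension $o(N^3)$. Indeed, if $F$ were a solution with $d<\tau N$, the multiples of the powers of $F$ would violate this bound.

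Put $t=\tau/2$. The equation for $\tau$ reads $g=\frac43t\,\nu(t)$. Index the monomial $(e_3^{u_1}e_2^{u_2-u_1}e_1^{u_3-u_2}e_0^{\tau-u_3})^N$ by the point $0\leq u_1\leq u_2\leq u_3\leq\tau$. Take $p_k=\e p_k'$, keep $q_k$ fixed, and argue as in (d) with the functions $u_1+u_2$ and $u_1+t$.

On the cell $u_2\leq t$, the equations of the $k$-th line become
\[
e_3-p_k'e_2+p_k'^2e_1=0,\qquad e_1-q_ke_0=0 .
\]
Put $z=e_1/e_0$. The monomials of this cell are the products $\big((e_3/e_1)^{u_1}(e_2/e_1)^{u_2-u_1}z^{u_3}\big)^N$, with $(u_1,u_2)\in\Delta_t$ and $u_2\leq u_3\leq2t$. So the solutions on this cell are the sections for the system $\cT(t,g)$, which has mean $2t$, with the weight $u_2$ placed at $z=0$. By Proposition \ref{triangle} they form a space of dimension $o(N^3)$. The cell $u_2\geq t$ gives the same system, by the symmetry $e_i\leftrightarrow e_{3-i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
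Put $\lambda=g-\tau$ and $D=\theta-\lambda x=(\tau+2)x-\delta$. Then $D^3=\tau^3-3g\tau+2g=0$. The other two boundary rays were recalled in the introduction, so we have to show that $D$ is nef and not big.

\vskip4pt
\noindent{\it The class $D$ is not big.}
Otherwise, there are integers $d$ and $N>0$, with $N$ even and $d<(\tau+2)N$, such that $\cO_C(dp)^{\boxtimes3}$ has a non-zero symmetric section vanishing to order $N$ along the diagonals of $C^3$. For fixed $d$ and $N$, this is a closed condition on the pointed curve $(C,p)$. It suffices to show that it does not hold for all pointed curves.

Suppose that it does. Identify $p_k$ with $q_k$ in $\PP^1$, for $k=1,\dots,g$, and take a pointed one-parameter smoothing of the resulting nodal curve, with smooth total space. We obtain a symmetric section on the triple fiber product that does not vanish identically on the special fiber.

Consider a point where the first two factors are at a node and the third is general. There the first two factors have the local equation $a_1b_1=a_2b_2$. Substitute $a_2=\zeta a_1$ and $b_1=\zeta b_2$, so that the diagonal becomes $\zeta=1$. The homogeneous part of degree $j$ of the section in $(a_1,b_2)$ is a polynomial of degree at most $j$ in $\zeta$. It is divisible by $(\zeta-1)^N$, and hence it vanishes for $j<N$. Setting $\zeta=0$, we see that the pull-back of the section to $(\PP^1)^3$ has multiplicity at least $N$ along the lines $\{y_1=p_k,\ y_2=q_k\}$. Dividing by $\prod_{i<j}(y_i-y_j)^N$, we obtain a polynomial of degree $d-2N<\tau N$ in each variable. This contradicts Theorem \ref{lines}.

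\vskip4pt
\noindent{\it The class $D$ is nef.}
Let $S=p+C_2\subset C_3$. By \cite{Kou}, the class $\theta-ax$ is ample on $C_2$ for $0\leq a<g-g/\lfloor\sqrt g\rfloor$. This range contains $[0,\lambda]$. Fix a line bundle $\Theta$ of class $\theta$, and put $M_j=\Theta^{\otimes N}(-jS)$ for $0\leq j\leq\lambda N$. Let $r_j$ be the rank of the restriction map $H^0(C_3,M_j)\to H^0(S,M_j)$. Since $\theta$ is nef and $D$ has volume zero, we have
\[
\sum_jr_j=\frac{\theta^3}6N^3+o(N^3).
\]
On the other hand, the Riemann-Roch formula on $S$ gives
\[
\sum_jh^0(S,M_j)=\frac{\theta^3-D^3}6N^3+o(N^3).
\]
As $D^3=0$, the coranks of the restriction maps add up to $o(N^3)$.

Suppose that $D\cdot\Gamma<0$ for an irreducible curve $\Gamma\subset C_3$. Choose an ample line bundle $A$ such that $T_{C_3}\otimes A$ is globally generated. A section of $M_j$ with multiplicity $k$ along $\Gamma$ gives a non-zero section of $\Sym^k\Omega_{C_3}\otimes M_j$ on the normalization of $\Gamma$. Hence $M_j\cdot\Gamma+kA\cdot\Gamma\geq0$. So there is $c>0$ such that, for $(\lambda-c)N\leq j\leq\lambda N$, every section of $M_j$ has multiplicity at least $cN$ along $\Gamma$. The ample divisor $S$ meets $\Gamma$. After decreasing $c$, the ample bundles $M_j|_S$ separate jets of order $cN$ at a point of $S\cap\Gamma$. The coranks then add up to at least a positive constant times $N^3$, a contradiction.
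\end{proof}

\end{document}
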